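\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fq}{\mathfrak q}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Regular covers in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
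\subjclass[2020]{14B05, 14G17, 13H05, 13A50, 14J42}

\begin{abstract}
If a normal singularity of residue characteristic $p$ has a finite regular cover, then the degrees of all such covers are exactly the multiples of one number $p^e|\pi|$, where $\pi$ is the local fundamental group. In particular, the base of a Lagrangian fibration in characteristic $p$ has quotient singularities up to a cover of $p$-power degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a smooth symplectic variety of dimension $2n$ over an algebraically closed field $k$, and let $f:M\to X$ be a Lagrangian fibration onto a normal variety. All fibers of $f$ have dimension $n$. If we cut $M$ by $n$ general hypersurfaces through a point, we see that $X$ is \'etale locally a finite image of a smooth variety. More generally, a \textit{regular cover} of a local domain $R$ is a finite injective homomorphism $R\to S$ to a regular local ring. Its \textit{degree} $[S:R]$ is the degree of the extension of fraction fields.

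Suppose first that $M$ is a complex projective irreducible symplectic manifold. Hwang \cite{Hwa08} showed that $X\cong \PP^n$ if $X$ is smooth. For $n=2$, Ou \cite{Ou19} left only one singular candidate for $X$, and Huybrechts and Xu \cite{HX22} ruled it out. These two papers use that the singularities of $X$ are quotient singularities, which is classical for surfaces. Gurjar conjectured that this holds for all normal finite images of complex manifolds (see \cite{Gur03} and \cite[2.24]{Kol07}). For bases of Lagrangian fibrations it was established in \cite{Ope26}, together with the isomorphism $X\cong\PP^n$. The conjecture itself was then proved in \cite{Xu26} and \cite{Loc26}.

\begin{thm}[{\cite{Xu26}}]\label{thm-Xu}
Let $Y\to X$ be a finite surjective morphism from a smooth variety to a normal variety over $k$. If its degree is invertible in $k$, then $X$ has quotient singularities.
\end{thm}

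In characteristic $p$, nothing makes the degree of a slice of a fibration prime to $p$, and the conclusion has to change. The singularity $xy=z^p$ has a regular cover, yet it has no non-trivial cover which is \'etale in codimension $1$ (see \cite{Art77} for more examples). The Chevalley--Shephard--Todd theorem also fails for groups of order divisible by $p$ (see \cite{KM97}). This paper finds the form that Theorem \ref{thm-Xu} takes for arbitrary covers, which may be wildly ramified, inseparable, or of mixed characteristic.

From now on $k$ has characteristic $p>0$. A \textit{germ} is a normal noetherian local domain $R$ of positive dimension, with residue field $k$, which is either complete or the henselisation of a $k$-variety at a closed point. A complete germ may have mixed characteristic. We write $\pi(R)$ for the \'etale fundamental group of the regular locus of $\Spec R$. By purity, its order divides the degree of every regular cover. Our main result says that, away from $p$, there is no other constraint.

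\begin{thm}\label{main-thm}
Let $R$ be a germ which has a regular cover. Then there is an integer $e\geqslant 0$ such that the degrees of the regular covers of $R$ are exactly the positive multiples of $p^e|\pi(R)|$.
\end{thm}

Thus a simply connected germ with a regular cover has one whose degree is a power of $p$. This is an analogue, for finite covers, of Temkin's theorem on $p$-alterations \cite{Tem17}, although the proofs are unrelated. The statement is optimal in two ways: every $e$ occurs, and ``of $p$-power degree'' cannot be replaced by ``purely inseparable'' (Remark \ref{rem-sharp}). For fibrations we obtain the following.

\begin{cor}\label{cor-fibration}
Let $f:M\to X$ be a surjective equidimensional morphism from a smooth variety to a normal variety over $k$, for instance a Lagrangian fibration. Then every closed point of $X$ has an \'etale neighbourhood $U$ with finite surjective morphisms
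$$Y\longrightarrow U'\longrightarrow U$$
such that $Y$ is smooth, $Y\to U'$ has $p$-power degree, and $U'\to U$ is Galois and \'etale in codimension $1$.
\end{cor}

This is a local statement. We do not decide when the base of a Lagrangian fibration in characteristic $p$ is a projective space.

The next corollary extends Theorem \ref{thm-Xu} to mixed characteristic. It also gives versions of the Chevalley--Shephard--Todd theorem (see \cite{Ser68}) and of Steinberg's fixed point theorem with no hypothesis on the order of the group. For Weyl groups, compare \cite{Ste75}.

\begin{cor}\label{cor-groups}
\begin{enumerate}
\item If a germ $R$ has a regular cover of degree prime to $p$, then $R$ is the ring of invariants of a regular germ under a finite group of order prime to $p$.
\item Let a finite group $G$ act faithfully on a complete regular germ $S$, and trivially on its residue field. Assume that $G$ is generated by reflections, that is, by elements which fix some prime divisor pointwise. Then $S^G$ has a regular cover of $p$-power degree. Moreover, in the inertia group of any prime of $S$, the subgroup generated by reflections has $p$-power index.
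\end{enumerate}
\end{cor}

There is also a global consequence. Lazarsfeld \cite{Laz84} proved that a smooth complex image of $\PP^n$ of positive dimension is $\PP^n$. In characteristic $2$, every odd-dimensional smooth quadric is such an image. The topological part of his theorem survives away from $p$, without any separability assumption.

\begin{thm}\label{thm-lazarsfeld}
Let $\PP^n\to X$ be a surjective morphism onto a smooth projective variety of dimension $n\geqslant 1$ over $k$. Then $X$ has an ample divisor $H$ such that $H^n$ is a power of $p$, and
$$H^*(X,\ZZ/\ell)=(\ZZ/\ell)[H]/(H^{n+1})\qquad\text{for every prime }\ell\neq p.$$
\end{thm}

The proof of Theorem \ref{main-thm} does not use Theorem \ref{thm-Xu}. It has two steps. Let $(R,\m)$ be a germ of dimension $d$. We call an $R$-algebra $C$ \textit{Cohen--Macaulay} if $H^i_\m(C)=0$ for $i<d$; no finiteness is required. The first step characterises the regular covers of minimal degree (section \ref{sec-minimal}).

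\begin{thm}\label{thm-minimal}
A regular cover $S$ of a germ $R$ has minimal degree if and only if
\begin{equation}\label{eq-rigid}
s(\m_S)C=t(\m_S)C
\end{equation}
for every Cohen--Macaulay $R$-algebra $C$ and all $R$-algebra homomorphisms $s,t:S\to C$. In this case, $[S:R]$ divides the degree of every regular cover of $R$.
\end{thm}

In the second step we take for $C$ two copies of the absolute integral closure of $R$, glued along a divisor. This gives the following result (section \ref{sec-sc}).

\begin{thm}\label{thm-sc}
Let $R$ be a germ with $\pi(R)=1$, and let $S$ be a regular cover of minimal degree. Then $[S:R]$ is a power of $p$.
\end{thm}

Three known results carry the argument. They are the Cohen--Macaulay property of absolute integral closures, due to Hochster--Huneke and Bhatt, the Ferrand--Vasconcelos criterion for complete intersections, and Popescu's desingularisation theorem. The flatness of big Cohen--Macaulay algebras over regular subrings, and the idea of adjoining variables to force a relation, come from the work of Hochster and Huneke.

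\section{Notation}

Rings are commutative with unit. The maximal ideal of a local ring $S$ is $\m_S$, and we write $\m=\m_R$ for the germ $R$ under study. Its dimension is $d$ and its fraction field is $F$. We write $\len$ for length and $\mult$ for Hilbert--Samuel multiplicity. Cohomology with coefficients in $\ZZ/\ell$ or $\mathbb Q_\ell$ is \'etale cohomology, and Tate twists are omitted.

A germ is excellent and strictly henselian, and a normal domain which is a finite extension of a germ is a germ. By Cohen's structure theorem or Noether normalisation, $R$ is finite over a regular local subring $A$ which is one of
\begin{equation}\label{eq-A}
k[[a_1,\dots,a_d]],\qquad W(k)[[a_2,\dots,a_d]],\qquad k[a_1,\dots,a_d]^h_{(a_1,\dots,a_d)}.
\end{equation}
We fix such an $A$. A regular cover $S$ of $R$ is free over $A$, so that $\len(S/\m_AS)=[S:R][R:A]$.

For a domain $O$, we denote by $O^+$ its integral closure in an algebraic closure of $\Frac O$. The ring $R^+$ is local, with maximal ideal $\m^+$ and residue field $k$. Every regular cover of $R$ embeds in it. We put $\Gamma=\Aut(R^+/R)$, the absolute Galois group of $F$. The \textit{inertia group} of a prime $\fP$ of $R^+$ consists of the $g\in\Gamma$ with $g(b)-b\in\fP$ for all $b\in R^+$. The same definition applies to other group actions.

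We use the notation $\pi(O)$ for any excellent normal strictly henselian local domain $O$.

\section{Covers of minimal degree}\label{sec-minimal}

This section is devoted to Theorem \ref{thm-minimal}.

\medskip
\textit{Outline of the proof of Theorem \ref{thm-minimal}.} After completing $C$, both $s$ and $t$ are flat. Let $\n$ be the largest proper ideal of $S$ with $s(\n)C=t(\n)C$. It is generated by a regular sequence. If there were a regular ring between $R$ and $S$ whose maximal ideal generates $\n$, it would be a cover of degree $[S:R]/\len(S/\n)$. We do not look for such a ring inside $S$. Instead, we construct one after enlarging the residue field of $S$, and then specialise its residue field back to $k$. For a cover of minimal degree this forces $\n=\m_S$.

\subsection{Cohen--Macaulay algebras}

Our supply of Cohen--Macaulay algebras comes from the following theorem.

\begin{thm}[{\cite{HH92}, \cite[Thm. 5.1]{Bha20}}]\label{thm-plus}
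Let $O$ be an excellent henselian local domain of residue characteristic $p>0$. Then $H^i_{\m_O}(O^+)=0$ for $i<\dim O$.
\end{thm}

\begin{lemma}\label{lem-flat}
Let $S$ be a regular cover of $R$, let $C$ be a Cohen--Macaulay $R$-algebra, and let $S\to C$ be an $R$-algebra homomorphism. Then $\Tor^S_i(k,C)=0$ for $i>0$, and the $\m$-adic completion $\widehat C$ is flat over $S$.
\end{lemma}

\begin{proof}
The ideal $\m S$ is $\m_S$-primary. Hence $H^i_{\m_S}(C)=0$ for $i<d$, and so $\Ext^i_S(k,C)=0$ for $i<d$. The Koszul resolution of $k$ is self-dual, which gives $\Tor_i^S(k,C)\cong\Ext_S^{d-i}(k,C)=0$ for $i>0$. The flatness of the completion follows from the vanishing of $\Tor_1$ (see \cite[Tag 0AGW]{Stacks}).
\end{proof}

Since $\widehat C/\m\widehat C=C/\m C$, an equality between ideals containing $\m C$ can be checked in $\widehat C$.

\subsection{Invariant ideals}

In this subsection and the next one, $S$ is any regular local ring of dimension $d$. A \textit{correspondence} on $S$ is a ring $C$ with two flat homomorphisms $s,t:S\to C$. An element $f\in S$ is \textit{invariant} if $s(f)=t(f)$. An ideal $I$ is \textit{invariant} if $s(I)C=t(I)C$, and we then denote this ideal by $IC$. A sum of invariant ideals is invariant. Hence there is a largest proper invariant ideal, which we call $\n$.

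\begin{lemma}\label{lem-ci}
The ideal $\n$ is generated by a regular sequence.
\end{lemma}

\begin{proof}
By flatness, the base changes of the $S/\n$-module $\n/\n^2$ along $s$ and along $t$ are both isomorphic to $\n C/\n^2C$. Fitting ideals commute with base change. Thus the preimage in $S$ of any Fitting ideal of $\n/\n^2$ is an invariant ideal containing $\n$, and is equal to $\n$ or $S$. It follows that $\n/\n^2$ is free over the local ring $S/\n$. As $\n$ has finite projective dimension, the theorem of Ferrand and Vasconcelos \cite[Thm. 19.9]{Mat86} applies.
\end{proof}

We now describe a way to enlarge a correspondence without enlarging $\n$. Let $Z$ be a set of variables, possibly infinite. The \textit{content} $c(f)$ of $f\in C[Z]$ is the ideal generated by its coefficients. Let $C(Z)$ be the localisation of $C[Z]$ at the polynomials of content $C$. By McCoy's theorem, these polynomials are non-zero-divisors in $(C/I)[Z]$ for every ideal $I\subseteq C$. Hence, for $f\in C[Z]$,
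\begin{equation}\label{eq-content}
f\in IC(Z)\quad\Longleftrightarrow\quad c(f)\subseteq I.
\end{equation}
Similarly, $S(Z)$ is the localisation of $S[Z]$ at $\m_SS[Z]$. It is a regular local ring, flat over $S$, with maximal ideal $\m_SS(Z)$. For infinite $Z$, it is noetherian by \cite[$0_{\rm III}$, 10.3.1.3]{EGA}.

Let $\varphi$ be a $C$-algebra automorphism of $C[Z]$. It preserves every ideal $IC[Z]$. Therefore it preserves contents and extends to $C(Z)$. Define $s',t':S(Z)\to C(Z)$ as follows. The map $s'$ applies $s$ to the coefficients. The map $t'$ applies $t$ to the coefficients and then applies $\varphi$. Both maps are flat. We call this correspondence the \textit{extension defined by $\varphi$}. Invariant elements of $S$ remain invariant in $S(Z)$.

\begin{lemma}\label{lem-extension}
The largest proper invariant ideal of $S(Z)$ is $\n S(Z)$.
\end{lemma}

\begin{proof}
The ideal $\n S(Z)$ is proper and invariant. Let $J$ be any proper invariant ideal, and let $I\subseteq \m_S$ be the sum of the contents of the elements of $J\cap S[Z]$. Then $J\subseteq IS(Z)$. For $f\in J\cap S[Z]$, the polynomial $t'(f)$ lies in $s'(J)C(Z)\subseteq s(I)C(Z)$. By \eqref{eq-content},
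$$t(c(f))C=c(t'(f))\subseteq s(I)C.$$
Hence $t(I)C\subseteq s(I)C$. The same argument with $s'(f)$ gives the other inclusion. Thus $I$ is invariant, and $I\subseteq\n$.
\end{proof}

\subsection{Construction of a regular ring of invariants}

\begin{prop}\label{prop-descent}
Let $(C,s,t)$ be a correspondence on $S$. Assume that $\n$ is $\m_S$-primary and that $\n C$ lies in the Jacobson radical of $C$. Let $R\to S$ be a local homomorphism whose image consists of invariant elements. Then there is a local homomorphism $R\to T$ to a regular local ring of dimension $d$ such that
$$\len(S/\mathfrak aS)=\len(T/\mathfrak aT)\cdot\len(S/\n)$$
for every ideal $\mathfrak a\subseteq R$ for which $\mathfrak aS$ is $\m_S$-primary.
\end{prop}

\begin{proof}
We build a sequence of extensions $(S_j,C_j)$, $j\geqslant 1$. The two homomorphisms are called $s$ and $t$ at every stage.

The first extension provides invariant generators of $\n$. By Lemma \ref{lem-ci}, $\n$ is generated by a regular sequence $x=(x_1,\dots,x_d)$, which we view as a column vector. Write $t(x)=g\,s(x)$, where $g$ is a $d\times d$ matrix over $C$. Both $s(x)$ and $t(x)$ are bases of $\n C/\n^2C$ over $C/\n C$. Hence $\det g$ is a unit modulo $\n C$, and therefore a unit. Let $Z$ be a $d\times d$ matrix of variables, and let $(S_1,C_1)$ be the extension defined by $\varphi(Z)=Zg^{-1}$. Put $y=Zx$. Then
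$$t(y)=Zg^{-1}g\,s(x)=s(y).$$
Since $\det Z$ is a unit of $S_1$, the invariant elements $y_1,\dots,y_d$ form a regular sequence generating $\n S_1$. We also write $y_i$ for their images in the rings $C_j$.

The other extensions allow us to divide by $y$ among invariant elements. Suppose that $(S_j,C_j)$ is constructed, and let $f\in\n S_j$ be invariant. Write $f=\sum_i b_iy_i$ with $b_i\in S_j$. Then $\sum_i(t(b_i)-s(b_i))y_i=0$ in $C_j$. By flatness, the first Koszul homology of $y$ on $C_j$ vanishes. Hence there is an alternating matrix $(h_{il})$ over $C_j$ with
$$t(b_i)-s(b_i)=\sum_l h_{il}y_l\qquad\text{for all } i.$$
For each such $f$, take a generic alternating matrix $(Z^f_{il})$, whose entries with $i<l$ are new variables. Let $(S_{j+1},C_{j+1})$ be the extension in all these variables defined by $\varphi(Z^f_{il})=Z^f_{il}+h_{il}$. The elements
$$b_i'=b_i-\sum_lZ^f_{il}y_l$$
of $S_{j+1}$ are invariant, and $f=\sum_i b_i'y_i$.

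Let $S_\infty=\bigcup_j S_j$. It is a regular local ring, flat over $S$, with maximal ideal $\m_SS_\infty$. Let $T_\infty\subseteq S_\infty$ be the union of the rings of invariant elements of the $S_j$. Consider an invariant element $f\in S_j$. If it is a unit, its inverse is invariant. If not, it generates a proper invariant ideal, so $f\in\n S_j$ by Lemma \ref{lem-extension}. By construction $f$ then lies in $(y_1,\dots,y_d)T_\infty$. Thus $T_\infty$ is a local ring whose maximal ideal is generated by $y_1,\dots,y_d$.

Let $T$ be the completion of $T_\infty$. It is a noetherian local ring whose maximal ideal is generated by $d$ elements, and it receives a local homomorphism from $R$. The closed fiber of $T\to\widehat{S}_\infty$ is $S_\infty/\n S_\infty$, which is artinian of length $\len(S/\n)$. Hence $\dim T\geqslant d$, and $T$ is regular of dimension $d$. By \cite[Thm. 23.1]{Mat86}, $\widehat{S}_\infty$ is flat over $T$. The formula follows by computing the length of $\widehat S_\infty/\mathfrak a\widehat S_\infty$ from $S$ and from $T$.
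\end{proof}

\subsection{Specialisation of the residue field}

The residue field of $T$ is in general transcendental over $k$. The next lemma returns to $k$.

\begin{lemma}\label{lem-special}
Let $R$ be a germ, and let $R\to T$ be a local homomorphism to a regular local ring of dimension $d$. Assume that $r=\len(T/\m_AT)$ is finite. Then $R$ has a regular cover whose rank over $A$ is at most $r$.
\end{lemma}

\begin{proof}
By \cite[$0_{\rm III}$, 10.3.1]{EGA}, we may assume that $T$ is complete with algebraically closed residue field $K$. This does not change $r$. Put $A'=W(K)[[a_2,\dots,a_d]]$ in the second case of \eqref{eq-A}, and $A'=K[[a_1,\dots,a_d]]$ in the other two. Since $k$ and $K$ are perfect, their coefficient rings map uniquely, hence compatibly, to $T$. Thus $A\to T$ extends to $A'\to T$. This makes $T$ a finite $A'$-algebra. It is free of rank $r$, because $T$ is regular of dimension $d$. If $y=(y_1,\dots,y_d)$ generates $\m_T$, then
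\begin{equation}\label{eq-regular}
\m_AT\subseteq (y),\qquad A'/\m_AA'\xrightarrow{\ \sim\ }T/(y).
\end{equation}

The local homomorphism $A\to A'$ is flat, and its closed fiber is the separable field extension $K/k$. It is therefore formally smooth for the adic topologies. Since $A$ is excellent, it is a regular homomorphism \cite{And74}. By Popescu's theorem \cite{Pop86}, $A'$ is a filtered colimit of smooth $A$-algebras $A_\lambda$. Consider the free algebra $T$, the $A$-algebra homomorphism $R\to T$, the elements $y_i$, and the conditions \eqref{eq-regular}. These data are finitely presented, so they descend to some $A_\lambda$.

The ring $A_\lambda/\m_AA_\lambda$ is not zero, since it maps to $K$. Hence it has a $k$-point. As $A$ is henselian, this point lifts to an $A$-algebra homomorphism $A_\lambda\to A$. By base change we obtain a free $A$-algebra $T_0$ of rank $r$, an $A$-algebra homomorphism $R\to T_0$, and a maximal ideal of $T_0$ generated by $d$ elements. The ring $T_0$ is a product of local rings. Let $S_0$ be the factor corresponding to this maximal ideal. It is free over $A$, of positive rank at most $r$. So it has dimension $d$, and is regular. The map $R\to S_0$ is finite. It is injective because $R$ is a domain of dimension $d$.
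\end{proof}

\subsection{Proof of Theorem \ref{thm-minimal}}

\begin{proof}[Proof of Theorem \ref{thm-minimal}]
Assume that $S$ has minimal degree, and let $C$, $s$, $t$ be as in the statement. We may replace $C$ by its $\m$-adic completion. By Lemma \ref{lem-flat}, we then have a correspondence on $S$. The ideal $\m S$ is invariant, so $\n$ is $\m_S$-primary. A power of $\n C$ lies in $\m C$, so $\n C$ lies in the Jacobson radical. We apply Proposition \ref{prop-descent} with $\mathfrak a=\m_AR$, and then Lemma \ref{lem-special}. This gives a regular cover of $R$ of degree at most $[S:R]/\len(S/\n)$. By minimality $\n=\m_S$, which is \eqref{eq-rigid}.

Conversely, assume that $S$ satisfies \eqref{eq-rigid} for all $C$, $s$, $t$. Let $S'$ be any regular cover. It is enough to show that $[S:R]$ divides $[S':R]$. Embed $S$ and $S'$ in $R^+$, and let $B$ be the $\m$-adic completion of $R^+$. By Theorem \ref{thm-plus} and Lemma \ref{lem-flat}, $B$ is flat over $S'$. It is faithfully flat because $\m B\neq B$.

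The ring $C=B\otimes_{S'}B$ is flat over $S'$, hence is a Cohen--Macaulay $R$-algebra. Apply \eqref{eq-rigid} to the two maps $S\to B\rightrightarrows C$. It says that the two extensions of the ideal $\m_SB$ to $C$ agree. By faithfully flat descent, $\m_SB=IB$ for an ideal $I\subseteq S'$ which contains $\m S'$. Hence $\m_SR^+=IR^+$. Both ideals are finitely generated, so $\m_SD=ID$ for some finite $R$-subalgebra $D\subseteq R^+$ containing $S$ and $S'$. All the local rings here have residue field $k$, so
$$[D:S]=\mult(\m_SD)=\mult(ID)=[D:S']\mult(I).$$
Therefore $[S':R]=\mult(I)\,[S:R]$.
\end{proof}

\section{Simply connected germs}\label{sec-sc}

Here we prove Theorem \ref{thm-sc} and deduce the other results of the introduction.

\medskip
\textit{Outline of the proof of Theorem \ref{thm-sc}.} By Theorem \ref{thm-minimal}, the group $\Gamma$ acts on the cotangent space of $S$, although it need not act on $S$. We show that the inertia groups of divisors act trivially. If $\pi(R)=1$, then all of $\Gamma$ acts trivially. So an element of $S$ has the same leading term as all its conjugates, and this can only happen in an extension of $p$-power degree.

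\subsection{Preliminaries}

The following consequences of the purity of the branch locus are standard.

\begin{lemma}\label{lem-pi}
Let $O$ be an excellent normal strictly henselian local domain with a regular cover $S$.
\begin{enumerate}
\item The group $\pi(O)$ is finite. The corresponding normal Galois extension $O'$ embeds in $S$ over $O$, and $\pi(O')=1$.
\item If $O=S^G$ for a finite group $G$ acting faithfully, then $\pi(O)=G/W$, where $W$ is generated by the inertia groups of the height one primes of $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be the regular locus of $\Spec O$. Its preimage in $\Spec S$ has a complement of codimension at least $2$, and is simply connected by purity. It therefore dominates every connected finite \'etale cover of $U$. This shows that $\pi(O)$ is finite and that $O'$ embeds in $S$. The regular locus of $\Spec O'$ contains the universal cover of $U$ as a dense open subset, so $\pi(O')=1$. For (2), by purity $S^N$ is \'etale over $U$ if and only if the normal subgroup $N$ contains $W$.
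\end{proof}

\subsection{The action of the inertia groups}

Let $S\subseteq R^+$ be a regular cover of minimal degree. Choose generators $x_1,\dots,x_d$ of $\m_S$, and put $\fN=\m_SR^+$. Apply Theorem \ref{thm-minimal} to $C=R^+$, with $s$ the inclusion and $t=g\circ s$ for $g\in\Gamma$. It shows that $\fN$ is stable under $\Gamma$. Thus $\Gamma$ acts linearly on the $k$-vector space
$$V=\fN/\m^+\fN,$$
which is spanned by the classes of the $x_i$. The kernel of this action is open, since it contains $\Aut(R^+/S)$.

\begin{prop}\label{prop-inertia}
The action of $\Gamma$ on $V$ factors through $\pi(R)$.
\end{prop}

\begin{proof}
By purity, it suffices to show that the inertia group of each height one prime $\fP$ of $R^+$ acts trivially. Let $g$ belong to this group, and put
$$C=\{(b',b'')\in R^+\times R^+\ :\ b'-b''\in\fP\}.$$
There is an exact sequence
$$0\to C\to R^+\times R^+\to R^+/\fP\to 0.$$
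The ring $R^+/\fP$ is the absolute integral closure of $R/(\fP\cap R)$, which has dimension $d-1$. By Theorem \ref{thm-plus}, we have $H^i_\m(R^+)=0$ and $H^{i-1}_\m(R^+/\fP)=0$ for $i<d$. Hence $C$ is Cohen--Macaulay.

Define $s,t:S\to C$ by $s(f)=(f,f)$ and $t(f)=(f,g(f))$. By Theorem \ref{thm-minimal}, $t(x_i)=\sum_j(c'_{ij},c''_{ij})\,s(x_j)$ for some $(c'_{ij},c''_{ij})\in C$. That is,
$$x_i=\sum_jc'_{ij}x_j,\qquad g(x_i)=\sum_jc''_{ij}x_j.$$
By Lemma \ref{lem-flat}, $\Tor_1^S(k,R^+)=0$. Hence every linear relation among the $x_j$ in $R^+$ has its coefficients in $\fN$. The first equation now shows that $(c'_{ij})$ is the identity matrix modulo $\m^+$. The same holds for $(c''_{ij})$, because $\fP\subseteq\m^+$. By the second equation, $g$ acts trivially on $V$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-sc} and Theorem \ref{main-thm}}

\begin{proof}[Proof of Theorem \ref{thm-sc}]
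We keep the notation above. By Proposition \ref{prop-inertia}, $\Gamma$ acts trivially on $V$. It then acts trivially on each $\fN^j/\m^+\fN^j$, $j\geqslant 0$, since this space is spanned over $k$ by monomials in the $x_i$.

Let $L=\Frac S$, and let $v$ be the discrete valuation of $L$ given by the $\m_S$-adic order. Extend it to a valuation $w$ of $\Frac R^+$. Then $w$ is non-negative on $R^+$ and positive on $\m^+$. If $f\in S$ has order $j$, then $g(f)-f\in\m^+\fN^j$ for all $g\in\Gamma$, so that $w(g(f)-f)>j$. By taking quotients we get
\begin{equation}\label{eq-leading}
w\left(\frac{g(f)}{f}-1\right)>0\qquad\text{for all } f\in L^\times\text{ and } g\in\Gamma.
\end{equation}
Every extension of $v|_F$ to $\Frac R^+$ has the form $w\circ g$. Thus \eqref{eq-leading} shows that $v$ is the only extension of $v|_F$ to $L$.

Write $[L:F]=qm$, where $q$ is a power of $p$ and $m$ is prime to $p$. Let $f\in L^\times$, and let $\sigma\in F$ be the $q$-th elementary symmetric function of the roots of its characteristic polynomial over $F$. These roots are conjugates of $f$, and $\binom{qm}{q}\equiv m$ modulo $p$. Hence \eqref{eq-leading} gives
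$$\sigma/m=f^q(1+\epsilon)\qquad\text{with } w(\epsilon)>0.$$
So $v(L^\times)/v(F^\times)$ is killed by $q$, and the residue field of $v$ is purely inseparable over that of $v|_F$.

Let $L_s$ be the separable closure of $F$ in $L$. The discrete valuation $v|_F$ has a unique extension to $L_s$, and its ramification index and residue degree are powers of $p$. Since $L_s/F$ is separable, their product is $[L_s:F]$ (see \cite[I, \S 4]{Ser79}). The degree $[L:L_s]$ is a power of $p$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
Let $R'$ be the Galois extension of $R$ with group $\pi(R)$. By Lemma \ref{lem-pi}, the regular covers of $R$ are those of $R'$, and $\pi(R')=1$. Let $S$ be one of minimal degree. By Theorem \ref{thm-sc}, $[S:R']=p^e$ for some $e$, so $[S:R]=p^e|\pi(R)|$. By Theorem \ref{thm-minimal}, this number divides the degree of every regular cover. Conversely, if $x_1$ is a regular parameter of $S$ and $m\geqslant1$, then $S[z]/(z^m-x_1)$ is a regular cover of degree $m[S:R]$.
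\end{proof}

\subsection{Proof of the applications}

\begin{proof}[Proof of Corollary \ref{cor-fibration}]
We may assume that $d=\dim X>0$. Let $x\in X$ and $z\in f^{-1}(x)$ be closed points, and put $R=\mathcal O^h_{X,x}$. By prime avoidance, a part of some regular system of parameters of $\mathcal O^h_{M,z}$ restricts to a system of parameters of the fiber. The quotient $T$ by these elements is regular of dimension $d$, and $T/\m T$ is artinian. By Lemma \ref{lem-special}, $R$ has a regular cover. Theorem \ref{main-thm} and Lemma \ref{lem-pi} give finite extensions $R\subseteq R'\subseteq S$, where $S$ is regular, $[S:R']=p^e$, and $R'/R$ is Galois and \'etale in codimension $1$. They spread out over an \'etale neighbourhood of $x$, and have the stated properties after we shrink it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-groups}]
(1) The number $p^e|\pi(R)|$ is prime to $p$. Hence $e=0$, and the Galois extension of $R$ with group $\pi(R)$ is regular.

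(2) The ring $R=S^G$ is a complete germ, and $\pi(R)=1$ by Lemma \ref{lem-pi}. By Theorem \ref{main-thm}, it has a regular cover $T$ of degree $p^e$. Let $\fQ$ be a prime of $S$ with inertia group $G_\fQ$, and put $\fq=\fQ\cap R$. The ring $T\otimes_RR^{sh}_\fq$ is a product of regular covers of $R^{sh}_\fq$, whose degrees add up to $p^e$. By Lemma \ref{lem-pi}(1), each of these degrees is divisible by $|\pi(R^{sh}_\fq)|$. So $\pi(R^{sh}_\fq)$ is a $p$-group. On the other hand, $R_\fq^{sh}=(S^{sh}_\fQ)^{G_\fQ}$. By Lemma \ref{lem-pi}(2), $\pi(R^{sh}_\fq)$ is the quotient of $G_\fQ$ by a subgroup generated by reflections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lazarsfeld}]
The morphism $\PP^n\to X$ is finite, and it lifts to every connected finite \'etale cover $X'$ of $X$. The $\mathbb Q_\ell$-cohomology of $X'$ injects into that of $\PP^n$, so $X'$ has Euler characteristic $n+1$. This applies to $X$ too. Hence $X$ is simply connected. Moreover, its group of divisors modulo numerical equivalence is infinite cyclic. Let $H$ be an ample generator, and let $\mathcal O(m)$ be its pullback to $\PP^n$.

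Let $R$ be the henselisation of the normal cone $\Spec\bigoplus_{i\geqslant0}H^0(X,iH)$ at its vertex. The finite morphism from $\mathbb A^{n+1}$ to the cone gives a regular cover $S$ of $R$. Let $Y\to\Spec R$ be the resolution obtained by base change from the total space of $\mathcal O_X(-H)$. Let $E\cong X$ be the zero section, and let $U=Y\setminus E$ be the punctured spectrum of $R$. Fix a prime $\ell\neq p$, and take coefficients in $\ZZ/\ell$. By proper base change, $H^*(Y)=H^*(X)$. The Gysin sequence of $E$ becomes
\begin{equation}\label{eq-gysin}
\cdots\to H^{i-2}(X)\xrightarrow{\ -H\ }H^i(X)\to H^i(U)\to H^{i-1}(X)\to\cdots.
\end{equation}
We have $H^1(X)=0$. The class of $H$ in $H^2(X)$ is not zero, because $H$ is not divisible by $\ell$ in the Picard group. Hence $H^1(U)=0$.

We claim that $\pi(R)=1$. The function field of the cone is $k(X)(u)$, where $u$ is homogeneous of degree one and is a uniformiser along $E$. The function field of $\mathbb A^{n+1}$ lies in $\overline{k(X)}(u^{1/m})$. Thus every separable subextension of $\Frac S/\Frac R$ is tamely ramified along $E$. By Lemma \ref{lem-pi}, this applies to the Galois extension $R'$ with group $\pi(R)$. Let $Y'$ be the normalisation of $Y$ in $\Frac R'$. The reduced preimage of $E$ in $Y'$ is regular by Abhyankar's lemma. It is connected, being the closed fiber of the proper birational morphism $Y'\to\Spec R'$. So it is irreducible, and its inertia group $I$ is a normal cyclic subgroup of $\pi(R)$, of order prime to $p$. The cover $Y'/I\to Y$ is \'etale, and $\pi_1(Y)=\pi_1(X)=1$. Hence $\pi(R)=I$. As $H^1(U,\ZZ/\ell)=0$ for all $\ell\neq p$, the claim follows.

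By Theorem \ref{main-thm}, $R$ has a regular cover of $p$-power degree. Its punctured spectrum $U'$ is finite and flat over $U$, since both are regular. The trace shows that $H^i(U)$ injects into $H^i(U')$, which vanishes for $0<i<2n+1$. By \eqref{eq-gysin}, the ring $H^*(X)$ is generated by $H$. Since $H^{2n}(X)\neq0$, this ring is $(\ZZ/\ell)[H]/(H^{n+1})$, and the number $H^n$ is prime to $\ell$. This holds for every $\ell\neq p$.
\end{proof}

\begin{rem}\label{rem-sharp}
Two examples show that Theorem \ref{main-thm} cannot be improved.

(1) Let $q=p^e$ and $R=k[[u^q,uv,v^q]]$. The regular cover $k[[u,v]]$ is purely inseparable of degree $q$, so $\pi(R)=1$. The class group of $R$ is cyclic of order $q$, and it is killed by the degree of any regular cover. Hence the minimal degree is $p^e$.

(2) Let $\ZZ/p$ act on $S=k[[z,u_1,u_2,v_1,v_2]]$ by $v_i\mapsto v_i+zu_i$, fixing the other variables. Let $R$ be the ring of invariants. The generator fixes the divisor $z=0$ pointwise, so $\pi(R)=1$. It also lies in the inertia group of $\fQ=(u_1,u_2)$, but not in that of any height one prime contained in $\fQ$. So $\pi(R^{sh}_\fq)=\ZZ/p$ for $\fq=\fQ\cap R$. By Lemma \ref{lem-pi}, no regular cover of $R$ is purely inseparable. The minimal degree is $p$.
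\end{rem}

\end{document}
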